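# Spectrum of quantum integrable systems and radii of convergence of $p$-adic linear differential equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the radii of convergence of a $p$-adic linear differential operator as functions of its coefficients. On the projective line, for any order and any singularities, we prove that the solvable operators form the joint Berkovich spectrum of the Gaudin Hamiltonians. All the spectral radii of every operator are given by extremal functions of this one spectrum. In the Fuchsian case with good reduction, the spectrum is the polynomially convex hull of the operators whose solutions are all polynomials. On a curve of higher genus with good reduction, we identify the spectrum of the quantum Hitchin Hamiltonians of $\mathrm{SL}_n$, for $p\nmid n$, with the set of solvable opers. We also prove that the Beilinson–Drinfeld correspondence preserves the $p$-adic radius of convergence.

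## 1. Introduction

The solutions of a $p$-adic linear differential equation usually stop converging before they reach a singularity. The radii at which they stop govern the decompositions and the index of the equation. For a fixed equation, their dependence on the point is well understood [Bal10, PP15]. T. A. Azzouz [Azz24, Azz23] showed that the spectral radii can be read from a spectrum in the sense of Berkovich, and studied both under perturbation of the connection. That spectrum is attached to a single connection $\nabla$, and records the radii of the twists $\nabla-a$.

Much less is known about the global dependence on the equation. Once its order and singularities are fixed, a scalar equation depends on finitely many parameters. At a given prime, Dwork's accessory parameter problem [Dwo81, Dwo90] asks for which values of them the equation is *solvable*, meaning that its spectral radii are maximal. The answer is classical for hypergeometric equations. Beyond rigid cases, the results we know concern the reduction modulo $p$ [Dwo90, Bou07], a family of order two that F. Beukers treated as an eigenvalue problem [Beu02], and qualitative properties such as continuity and compactness [AY26].

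Our aim is to give a spectral answer in every order, and to extend the dictionary between spectrum and radii from one equation to the whole parameter space.

Let us fix the setting. The field $F$ is complete, algebraically closed and of characteristic $0$. Its ring of integers is $F^\circ$, and its residue field $\widetilde F$ has characteristic $p>0$. We normalize $|p|=1/p$ and put $\omega=|p|^{1/(p-1)}$. Gauss norms are written $|\cdot|_G$. The paper addresses three questions:

- identifying the solvable locus as a joint spectrum, and recovering all the radii from it;
- describing this locus by means of equations with polynomial solutions;
- comparing the radii on the two sides of the geometric Langlands correspondence for opers.

Let $Q\in F^\circ[T]$ be monic of degree $m\ge1$, possibly with multiple roots, and let $\partial=d/dT$. Consider
$$L=\partial^n+\sum_{d=1}^n\frac{\sum_{i=0}^{d(m-1)}H_{d,i}T^i}{Q(T)^d}\,\partial^{n-d}.\tag{1.1}$$
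Every monic operator over $F(T)$ takes this form after a coordinate change preserving the Gauss point. It suffices to move a residue class without singularities to infinity.

Put $A=F[H_{d,i}]$, and give $H_{d,i}$ degree $1$ and *weight* $d$. Let $A(l,k)$ be the space of polynomials of degree $\le l$ and weight $\le k$. Let $\mathrm{Op}$ be the Berkovich affine space of $A$. A point $\sigma\in\mathrm{Op}$ defines an operator $L_\sigma$, with spectral radii $R_1(\sigma)\le\dots\le R_n(\sigma)\le1$ at the Gauss point. To a bounded set $K\subset\mathrm{Op}$ we attach extremal functions in the style of Siciak [Sic62]:
$$\mathcal G_j(K,\sigma)=\sup\Big\{|P(\sigma)|^{1/l};\ l\ge1,\ P\in A(l,jl),\ \sup_K|P|\le1\Big\},\qquad1\le j\le n.$$

Let $\Lambda=F^\circ[\theta]/(Q(\theta))$. Let $B$ be the Tate algebra over $F$ of the affine space $\mathrm{Mat}_n(\Lambda)$, which has dimension $mn^2$. An element $X\in\mathfrak{gl}_n(\Lambda)$ acts on $B$ by $(Xf)(g)=\frac{d}{d\varepsilon}f(g+\varepsilon gX)|_{\varepsilon=0}$. With $e_{ab}$ the matrix units, Talalaev's column determinant [Tal06]
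$$\operatorname{cdet}\big(\delta_{ab}\,\partial+e_{ab}(\theta-T)^{-1}\big)\tag{1.2}$$
has the form (1.1), with commuting operators in place of the $H_{d,i}$. These are the *Gaudin Hamiltonians*. Their *joint spectrum* $\Sigma\subset\mathrm{Op}$ is the Berkovich spectrum [Ber90] of the closed algebra they generate. Thus $\sigma\in\Sigma$ means that $|P(\sigma)|\le\|P\|$ for all $P\in A$, where $\|\cdot\|$ is the operator norm.

**Theorem 1.1** (Section 4.2). *The operator $L_\sigma$ is solvable if and only if $\sigma\in\Sigma$. Moreover, for every $\sigma\in\mathrm{Op}$ and $1\le j\le n$,*
$$R_1(\sigma)\cdots R_j(\sigma)=\mathcal G_j(\Sigma,\sigma)^{-1}.\tag{1.3}$$

**Example 1.2.** Take $n=1$ and $Q=T$, so that $L=\partial-a/T$. The Hamiltonian $a$ is $z\,d/dz$ acting on $F\langle z\rangle$, and $\Sigma=\mathbb Z_p$. Formula (1.3) becomes $R_1^{-1}=\sup_l|\binom al|^{1/l}$ truncated below at $1$. This is the function $\mathcal R(\delta(a))$ underlying the dictionary of [Azz23]. For $n=2$ and $m=3$, the family already contains the Heun and Lamé equations.

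In this example $\Sigma$ is the closure of $\mathbb N$, the set of $a$ for which the solution is a polynomial. Let $\mathcal P\subset\mathrm{Op}(F)$ be the set of $\sigma$ such that $L_\sigma$ has $n$ independent polynomial solutions.

**Theorem 1.3** (Section 5). *Assume that the reduction of $Q$ has simple roots. Then $R_1(\sigma)\cdots R_j(\sigma)=\mathcal G_j(\mathcal P,\sigma)^{-1}$ for all $\sigma$ and $j$. In particular, $L_\sigma$ is solvable if and only if*
$$|P(\sigma)|\le\sup_{\mathcal P}|P|\qquad\text{for all }P\in A.$$

The definition of $\mathcal P$ is purely algebraic. So for $Q$ over a number field, a single set determines the radii of all the operators (1.1) at all primes of good reduction.

Now let $X$ be a smooth projective curve over $F^\circ$ with connected fibers of genus $g\ge2$, and let $n\ge2$ be prime to $p$. An *oper* is a differential operator $\Omega^{(1-n)/2}\to\Omega^{(1+n)/2}$ on $X_F$ of local form $\partial^n+a_2\partial^{n-2}+\dots+a_n$. Opers form an affine space $\mathrm{Op}$, whose algebra $A$ again has a degree and a weight (Section 4.3). The radii are taken at the type (2) point given by the special fiber.

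By Beilinson and Drinfeld [BD], $A$ acts by differential operators, the *quantum Hitchin Hamiltonians*, on half-densities on the stack $\mathrm{Bun}$ of $\mathrm{SL}_n$-bundles. The system $P\psi=P(\sigma)\psi$, $P\in A$, defines the Hecke eigensheaf attached to $\sigma$. Recall that a bundle is *very stable* if it has no nonzero nilpotent Higgs field. Let $\mathcal E\in\mathrm{Bun}(F^\circ)$ have very stable reduction. Let $\Sigma$ be the joint spectrum of $A$ on the $p$-adically completed half-densities on an affine chart around $\mathcal E$.

**Theorem 1.4** (Section 4.3).

1. *$\Sigma$ is the set of solvable opers, and (1.3) holds for all $\sigma$ and $j$.*
2. *Let $\sigma\in\mathrm{Op}(F)$. Every nonzero formal solution at $\mathcal E$ of the system $P\psi=P(\sigma)\psi$ has radius of convergence exactly $R_1(\sigma)$, radii being truncated at $1$.*

Over $\mathbb C$, the analytic Langlands correspondence matches the spectrum of these Hamiltonians with the opers having real monodromy [EFK23]. Part (1) is a $p$-adic counterpart, in which solvability replaces reality. The closest earlier result to part (2) is the description in characteristic $p$ by Bezrukavnikov and Travkin [BT16]. It involves the $p$-curvature, which for an integral oper only detects whether $R_1>\omega$.

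The link between Gaudin eigenvalues on finite-dimensional modules and polynomial solutions is due to Mukhin, Tarasov and Varchenko [MTV09]. Plücker coordinates of solution spaces are realized as Hamiltonians in [ALTZ14, KMT24]. What we need is control of their denominators *as operators*. We obtain it by writing the Cauchy kernel of (1.2) as an average of loop group elements, using the quantum MacMahon theorem. This gives an operator version of the Dwork–Robba bounds [DR80], and shows that points of $\Sigma$ are solvable. The converse and formula (1.3) come from a comparison of volumes, an idea borrowed from the theory of transfinite diameters [Zah75, BE21].

The paper is arranged as follows. Section 2 relates the radii to minors of Taylor coefficients. Section 3 proves (1.3) for any norm on $A$ satisfying two conditions. Section 4 checks these conditions for the Gaudin and Hitchin systems, and Section 5 checks them for the supremum norm on $\mathcal P$.

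## 2. Preliminaries

All norms are ultrametric. The letters $c$ and $C$ denote positive constants that may change from line to line. Legendre's formula gives
$$\omega^k\le|k!|\le p(k+1)\,\omega^k.\tag{2.1}$$

### 2.1. Spectral radii of a differential operator

**Convention 2.1.** $Y$ is a connected smooth affine curve over $F^\circ$, with connected nonempty special fiber and an étale coordinate $T$. For a complete extension $\Omega$ of $F$, we write $\mathscr H$ for the completion of the fraction field of $\mathcal O(Y)\otimes\Omega$ under the Gauss norm.

The map $f\mapsto\sum_i\partial^i(f)h^i/i!$ embeds $\mathscr H$ in $\mathscr H[[h]]$, and $|\partial^if/i!|\le|f|$. A monic $L\in\mathscr H[\partial]$ of order $n$ thus acts on $\mathscr H[[h]]$, with an $n$-dimensional space of solutions. Its spectral radius $R_i$ is the supremum of the $r\le1$ such that $n-i+1$ independent solutions converge on $|h|<r$. It is unchanged by extension of $\Omega$. We use two known facts.

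**Theorem 2.2.**

1. ([Rob75]; see [PP13, §3.6].) *A differential module over $\mathscr H$ is a direct sum of pure modules, that is, modules whose spectral radii are all equal.*
2. ([Azz23, Lemma 4.16].) *If monic operators $L_s$ of order $n$ converge coefficientwise to $L$, their spectral radii converge to those of $L$.*

**Lemma 2.3.** *Fix a basis of solutions of $L$. Let $m_{j,l}$ be the largest absolute value of a $j\times j$ minor of the matrix of their Taylor coefficients of order $\le l$. Then $\liminf_l m_{j,l}^{1/l}\ge(R_1\cdots R_j)^{-1}$.*

*Proof.* For $z=\sum z_ih^i$, put $N_l(z)=\max_{i\le l}|z_i|$. Suppose first that $L$ is pure of radius $R$, and that $R<r<1$ or $r=1$. We claim that, for all solutions $z$ and all $l\ge n-1$,
$$N_l(z)\ge c\,r^{-l}N_{n-1}(z).\tag{2.2}$$

This is clear for $r=1$. Otherwise, following Robba, give $\mathscr H[\partial]$ the norm $\|\sum c_i\partial^i/i!\|_r=\max|c_i|r^{-i}$. The left ideal generated by $L$ is dense. If it were not, the quotient by its closure would be a nonzero finite-dimensional normed space. A nonzero linear form $\phi$ on it would give a solution $\sum\phi(\partial^i/i!)h^i$ converging on $|h|<r$.

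So there is $D\in1+\mathscr H[\partial]L$, of some order $e$, with $\|D\|_r<1$. We have $\|(\partial^i/i!)D\|_r\le r^{-i}\|D\|_r$. Put $U_l=\max_{i\le l}r^i|z_i|$. From $z=Dz$ we get $U_l\le\|D\|_rU_{l+e}$. For $z\neq0$ and $l\ge n-1$, the maximum $U_{l+e}$ is therefore attained at an index greater than $l$. Hence $N_{l+e}(z)\ge r^{-l}U_{n-1}$, which gives (2.2).

In general, use Theorem 2.2(1) and choose a cyclic vector in each summand. A solution $z$ corresponds to a tuple $(z^{(k)})$ of solutions of pure operators. Each $z^{(k)}$ is obtained from $z$ by a fixed operator of order $<n$, so $N_l(z^{(k)})\le CN_{l+n}(z)$. Thus there is a basis $w_1,\dots,w_n$ of solutions such that, for large $l$,
$$N_l\Big(\sum c_aw_a\Big)\ge c\max_a|c_a|r_a^{-l},$$
with $r_a$ as close to $R_a$ as we wish. The span of $w_1,\dots,w_j$, truncated at order $l$, has an orthonormal basis in $\mathscr H^{l+1}$. Expressing this basis in the $w_a$ shows that some $j\times j$ minor of $w_1,\dots,w_j$ has absolute value at least $c^j(r_1\cdots r_j)^{-l}$. ∎

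### 2.2. Linear families of differential operators

**Definition 2.4.** A *linear family* is an operator $L=L_0+\sum_{\nu=1}^NH_\nu D_\nu$, where $L_0$ and the $D_\nu$ have coefficients in $\mathcal O(Y)\otimes F$, such that:

- $L_0$ is monic of order $n$;
- $D_\nu=\varphi_\nu\partial^{n-d_\nu}+(\text{lower order terms})$, with $1\le d_\nu\le n$ and $\varphi_\nu\in\mathcal O(Y)$;
- for each $d$, the reductions of the $\varphi_\nu$ with $d_\nu=d$ are linearly independent.

We give $H_\nu$ weight $d_\nu$, and define $A$, $A(l,k)$, $\mathrm{Op}$ and $\mathcal G_j$ as in the introduction. If $P$ has weight $\le k$, then $P^{[k]}$ denotes its part of weight $k$, called its *top part*. We put $\rho_j(\sigma)=R_1(\sigma)\cdots R_j(\sigma)$. The family (1.1) is linear, with $\mathcal O(Y)=F^\circ[T,1/Q]$.

Write $L=\partial^n+\sum a_d\partial^{n-d}$. The top part of $a_d$ is $\bar a_d=\sum_{d_\nu=d}H_\nu\varphi_\nu$. Let $\xi_1,\dots,\xi_n$ be the formal roots of $\bar L=\xi^n+\sum\bar a_d\xi^{n-d}$.

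Define $G_{i,b}\in A\otimes\mathcal O(Y)$ by $\partial^i\equiv\sum_{b<n}G_{i,b}\partial^b$ modulo the left ideal of $L$. The series $\sum_iG_{i,b}h^i/i!$ form a basis of solutions, and
$$G_{i+1,b}=\partial G_{i,b}+G_{i,b-1}-a_{n-b}G_{i,n-1}.\tag{2.3}$$
For a partition $\mu=(\mu_1\ge\dots\ge\mu_n\ge0)$, put $\Delta_\mu=\det(G_{\mu_a+n-a,\,n-b})_{1\le a,b\le n}$.

**Lemma 2.5.**

1. *$\Delta_\mu\in A(\mu_1,|\mu|)\otimes\mathcal O(Y)$, and its top part is the Schur polynomial $s_\mu(\xi_1,\dots,\xi_n)$.*
2. *Every $j\times j$ minor of $(G_{i,b})_{i\le l,\,b<n}$ lies in $A(l,jl)\otimes\mathcal O(Y)$.*
3. *For $\sigma\in\mathrm{Op}$ and $\varepsilon>0$, we have $|\Delta_\mu(\sigma)|_G\le Ce^{\varepsilon|\mu|}\omega^{|\mu|}\prod_aR_a(\sigma)^{-\mu_a}$, with $C$ independent of $\mu$.*

*Proof.* (1) By (2.3), $G_{i,b}$ has weight $\le i-b$. Its top part is the coefficient of $\xi^b$ in the remainder of $\xi^i$ modulo $\bar L$. The bialternant formula gives the statements on the weight.

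For the degree, consider the $\mu_1\times(\mu_1+n)$ matrix of coefficients of $L,\partial L,\dots,\partial^{\mu_1-1}L$. Its entries have degree $\le1$, and its last $\mu_1$ columns are unitriangular. The columns of $(G_{i,b})_{i<\mu_1+n}$ form a basis of its kernel, and their first $n$ rows are the identity. Complementary maximal minors of the two matrices therefore agree up to sign.

(2) Add the rows $i=b$ for the missing columns $b$. This shows that the minor is $0$ or $\pm\Delta_\mu$ with $\mu_1\le l$. Its weight is at most $jl$.

(3) Choose a basis of solutions $z_b=\sum z_{b,i}h^i$, with $z_b$ converging on $|h|<R_b$. Up to a fixed factor, $\Delta_\mu(\sigma)=\det(i_a!\,z_{b,i_a})$, where $i_a=\mu_a+n-a$. Apply (2.1) and the rearrangement inequality. ∎

## 3. Norms on the algebra of accessory parameters

Fix a linear family.

**Definition 3.1.** A submultiplicative $F$-algebra seminorm $\|\cdot\|$ on $A$, with $\|1\|=1$, is *admissible* if for some $c$:

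- **(A1)** $\omega^k|P^{[k]}|_G\le(k+2)^c\|P\|$ for all $k$ and all $P$ of weight $\le k$;
- **(A2)** $\|G_{i,n-1}(x)/i!\|\le(i+2)^c$ for all $i$ and all $x\in Y(F^\circ)$.

By (A1), it is a norm.

**Theorem 3.2.** *Let $\|\cdot\|$ be admissible, and let $\Sigma=\{\sigma;\ |P(\sigma)|\le\|P\|\text{ for all }P\in A\}$. Then $\Sigma$ is the set of solvable operators, and $\rho_j(\sigma)^{-1}=\mathcal G_j(\Sigma,\sigma)$ for all $\sigma$ and $j$.*

We fix an admissible norm for the rest of the section.

### 3.1. A basis of Mahler type

For $u\in A\otimes\mathcal O(Y)$, put $\|u\|=\sup_{x\in Y(F^\circ)}\|u(x)\|$. On $\mathcal O(Y)\otimes F$ this is the Gauss norm. Expanding $u$ in almost orthogonal bases of a finite-dimensional subspace of $A$ gives $\|\partial u\|\le\|u\|$. By (2.3) and descending induction on $b$, condition (A2) implies
$$\|G_{i,b}/i!\|\le(i+2)^c\qquad\text{for all }i,b.\tag{3.1}$$

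**Lemma 3.3.** *For each monomial $H^\alpha$, of weight $k_\alpha$, there is $b_\alpha\in A(|\alpha|,k_\alpha)$ with top part $H^\alpha$, such that:*

1. *$\|b_\alpha\|\le(k_\alpha+2)^c\omega^{k_\alpha}$;*
2. *for $\sigma\in\mathrm{Op}$ and $\varepsilon>0$ there is $C$ such that $|b_\alpha(\sigma)|\le Ce^{\varepsilon l}\omega^{k_\alpha}\rho_j(\sigma)^{-l}$ whenever $H^\alpha\in A(l,jl)$.*

*Proof.* The reductions of the $\varphi_\nu$ of given weight are independent. So there are $x_1,\dots,x_r\in Y(F^\circ)$ such that each $H_\nu$ is an $F^\circ$-linear combination of the $\bar a_{d_\nu}(x_s)$.

Up to sign, $\bar a_d$ is an elementary symmetric polynomial in the $\xi_a$. By Pieri's rule, a product of $e$ such polynomials is an integral combination of the $s_\mu$ with $\mu_1\le e$. Hence $H^\alpha$ is an $F^\circ$-linear combination of products
$$\prod_{s=1}^rs_{\mu^s}(\xi)(x_s),\qquad\sum_s|\mu^s|=k_\alpha,\qquad\sum_s\mu^s_1\le|\alpha|.$$
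Define $b_\alpha$ by replacing each $s_\mu$ by $\Delta_\mu$.

The number $r$ of factors is fixed, so (1) follows from (3.1) and (2.1). For (2), the partition $\mu=\sum_s\mu^s$ satisfies $\mu_1\le l$ and $|\mu|\le jl$. Hence $\prod R_a^{-\mu_a}\le\rho_j^{-l}$, and Lemma 2.5(3) applies. ∎

By triangularity, the $b_\alpha$ with $H^\alpha\in A(l,k)$ form a basis of $A(l,k)$.

### 3.2. Comparison of volumes

**Lemma 3.4.** *Let $|\cdot|$ be the maximum norm on $V=F^d$, let $\|\cdot\|$ be another norm, and let $K\ge1$. Assume that for every $v\ne0$ we have $\|v\|\le K|v|$, and that the last nonzero coordinate of $v$ has absolute value at most $K\|v\|$. If $\|w\|\le\zeta|w|$ on a nonzero subspace $W$, then $\zeta\ge K^{-2d/\dim W}$.*

*Proof.* Every basis satisfies $|\det(v_1,\dots,v_d)|\le K^d\prod\|v_i\|$. To see this, choose the $v_i$ for which the ratio of the $d$-th coordinate to the norm is largest. Use it to cancel the $d$-th coordinates of the others, which does not increase their norms, and proceed by induction.

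Apply this to a basis of $(F^\circ)^d$ whose first vectors span $W$. We get $1\le K^{2d}\zeta^{\dim W}$. ∎

We state the next estimate for modules, in view of Theorem 1.4(2). Let $\mathcal N=\bigoplus\mathbf e_iA$ be free of finite rank, with a weight $w_i\ge0$ assigned to each $\mathbf e_i$. Assume that $\mathcal N$ has a norm satisfying $\|vP\|\le\|v\|\|P\|$ and (A1). For $v=\sum\mathbf e_iP_i$, put $|v(\sigma)|=\max|P_i(\sigma)|$. Put $\mathcal N(l,k)=\bigoplus\mathbf e_iA(l,k)$.

**Proposition 3.5.** *Fix $\sigma$, $j$ and $\varepsilon>0$. For all large $l$ and all $v\in\mathcal N(l,jl)$,*
$$|v(\sigma)|\le e^{4\varepsilon l}\rho_j(\sigma)^{-l}\|v\|.$$

*Proof.* Let $\Omega$ be a complete algebraically closed field containing $\mathscr H(\sigma)(u_1,\dots,u_N)$ with its Gauss norm. Let $\sigma_s\in\mathrm{Op}$ be given by $H\mapsto H(\sigma)+p^su$. By Theorem 2.2(2), we can fix $\sigma'=\sigma_s$ with
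$$\rho:=\rho_j(\sigma')\ge e^{-\varepsilon}\rho_j(\sigma).$$
For $P\in A$, the number $|P(\sigma')|$ is the Gauss norm of $P(H(\sigma)+p^su)$. Undoing this affine substitution, we find $C_1\ge1$ such that
$$|P(\sigma)|\le|P(\sigma')|,\qquad\|P\|\le C_1^{\deg P}|P(\sigma')|.\tag{3.2}$$

Choose $0<\delta\le1$ with $(C_1/\rho)^\delta\le e^\varepsilon$. Let $v\ne0$ and $l'=\lfloor\delta l\rfloor$, and put
$$V=\mathcal N\big(l+l',\,j(l+l')\big),\qquad W=v\,A(l',l')\subset V.$$
Both dimensions grow like $l^N$, so $\dim V/\dim W$ is bounded independently of $l$ and $v$.

Choose $\pi\in F$ with $|\pi|=\omega$. Take on $V$ the basis $\pi^{-k_\alpha}\mathbf e_ib_\alpha$, ordered by increasing $w_i+k_\alpha$. By Lemma 3.3(1) and (A1), the assumptions of Lemma 3.4 hold with $K=(l+2)^c$.

By Lemma 3.3(2), we have $|w(\sigma')|\le Ce^{\varepsilon l}\rho^{-l-l'}|w|$ on $V$. For $w=vP\in W$, (3.2) then gives
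$$\|w\|\le C_1^{l'}\|v\|\,\frac{|w(\sigma')|}{|v(\sigma')|}\le\zeta|w|,\qquad\zeta=\frac{Ce^{2\varepsilon l}\rho^{-l}\|v\|}{|v(\sigma')|}.$$
Lemma 3.4 yields $\zeta\ge(l+2)^{-c}$. Since $|v(\sigma)|\le|v(\sigma')|$, the result follows. ∎

*Proof of Theorem 3.2.* Apply Proposition 3.5 with $\mathcal N=A$ to the powers of $P\in A(l,jl)$, and let $\varepsilon\to0$. Since $\lim\|P^s\|^{1/s}=\max_\Sigma|P|$ by [Ber90, Theorem 1.3.1], we get
$$|P(\sigma)|\le\rho_j(\sigma)^{-l}\max_\Sigma|P|.$$
Thus $\mathcal G_j(\Sigma,\sigma)\le\rho_j(\sigma)^{-1}$, and every solvable $\sigma$ lies in $\Sigma$.

Conversely, let $u$ be a $j\times j$ minor of $(G_{i,b}/i!)_{i\le l}$ with $|u(\sigma)|_G=m_{j,l}$. This Gauss norm is attained at every $x\in Y(F^\circ)$ outside finitely many residue classes. For such an $x$, the element $P=u(x)$ lies in $A(l,jl)$ by Lemma 2.5(2), and $\|P\|\le(l+2)^c$ by (3.1). Lemma 2.3 gives $\mathcal G_j(\Sigma,\sigma)\ge\rho_j(\sigma)^{-1}$. In particular, $R_1=1$ on $\Sigma$. ∎

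## 4. Main results of the paper

### 4.1. The Cauchy kernel of the universal operator

Let $\mathcal U$ be the enveloping algebra of $t^{-1}\mathfrak{gl}_n(F)[t^{-1}]$, with the derivation $\tau$ induced by $-d/dt$. Put $M=(\delta_{ab}\tau+e_{ab}t^{-1})$ and
$$\mathbf L=\operatorname{cdet}M=\sum_{w\in\mathfrak S_n}\operatorname{sgn}(w)M_{w(1)1}\cdots M_{w(n)n}=\tau^n+S_1\tau^{n-1}+\dots+S_n.$$
By [CM09, Theorem 3.1], the $S_d$ are $\mathfrak{gl}_n$-invariant. With their derivatives they generate a commutative algebra $\mathfrak z\subset\mathcal U$, the Feigin–Frenkel center. Let $\mathbf G_i\in\mathfrak z$ be the element $G_{i,n-1}$ attached to $\mathbf L$.

For a polynomial $\phi$ over $\mathbb Q$ in the entries of an $n\times n$ matrix $\Pi$, let $\langle\phi\rangle$ be the mean of $\phi(vv^*)$ over the unit sphere of $\mathbb C^n$. The mean of a monomial of degree $k$ is either $0$ or of the form
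$$\frac{(n-1)!\,\alpha!}{(k+n-1)!},\qquad\alpha\in\mathbb N^n,\ |\alpha|=k.\tag{4.1}$$
We extend $\langle\cdot\rangle$ linearly to coefficients in any $F$-vector space. It vanishes on the ideal of the variety of rank one idempotents.

**Proposition 4.1.** *In $\mathcal U[[h]]$ we have*
$$\sum_i\mathbf G_i\frac{h^i}{i!}=\frac{h^{n-1}}{(n-1)!}\Big\langle\exp\Big(-\sum_{r\ge1}\frac{h^r}{r}\,\Pi t^{-r}\Big)\Big\rangle.$$

*Proof.* The matrix $M$ satisfies $[M_{ab},M_{cd}]=[M_{cb},M_{ad}]$. For such a matrix, the quantum MacMahon theorem [GLZ06, MR14] states that
$$\operatorname{cdet}(u+M)^{-1}=\sum_{k\ge0}(-1)^ku^{-n-k}\operatorname{tr}(\mathrm{Sym}_k\,M_1\cdots M_k).$$
Here $\mathrm{Sym}_k$ is the projector onto symmetric tensors, and $M_i$ is $M$ acting on the $i$-th factor. By Schur's lemma, $\mathrm{Sym}_k=\binom{n+k-1}{k}\langle\Pi^{\otimes k}\rangle$. The mean is invariant under transposition, so
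$$\operatorname{cdet}(u+M)^{-1}=\big\langle(u+\tau+\Pi t^{-1})^{-n}\big\rangle.$$

The substitution $\tau\mapsto u+\tau$ embeds the ring of pseudo-differential operators $\mathcal U((\tau^{-1}))$ in $\mathcal U[\tau]((u^{-1}))$. Hence $\mathbf L^{-1}=\langle(\tau+\Pi t^{-1})^{-n}\rangle$.

For any monic $L$ of order $n$, the element $G_{i,n-1}$ is the coefficient of $\tau^{-1}$ in $\tau^iL^{-1}$. So $\sum\mathbf G_ih^i/i!$ is the mean of the corresponding series for $(\tau+\Pi t^{-1})^n$. That series is the solution beginning with $h^{n-1}/(n-1)!$ of the equation
$$\Big(\frac{d}{dh}+\sum_{r\ge0}h^r\,\Pi t^{-r-1}\Big)^ny=0.$$
The $\Pi t^{-r}$ commute with each other, which gives the formula. ∎

For an $F^\circ$-algebra $S$, let $\Gamma(S)$ be the group of finite sums $1+\sum_{r\ge1}Z_rt^{-r}$, where the $Z_r\in\mathrm{Mat}_n(S)$ have nilpotent entries. A *$\Gamma$-module* is a torsion-free $F^\circ$-module $\mathcal V$ with $S$-linear actions of $\Gamma(S)$ on $\mathcal V\otimes S$, functorial in $S$. By differentiation, $\mathcal U$ acts on $\mathcal V\otimes F$.

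**Corollary 4.2.** *For each $i$ there is $\gamma_i\in F$, with $|\gamma_i|\le(i+1)^{n-1}$, such that $(\mathbf G_i/i!)\mathcal V\subset\gamma_i\mathcal V$ for every $\Gamma$-module $\mathcal V$.*

*Proof.* For a generic matrix $Z$, the element $1-Zt^{-1}$ acts by a formal series $\sum_kc_k(Z)$. Here $c_k$ is homogeneous of degree $k$, with coefficients in $\operatorname{End}(\mathcal V)$. For an idempotent $\Pi$ we have $\exp(\Pi\log(1-h/t))=1-h\Pi t^{-1}$. Proposition 4.1 therefore shows that, for $i=k+n-1$,
$$\mathbf G_i/i!\quad\text{acts as}\quad\langle c_k(\Pi)\rangle/(n-1)!.\tag{4.2}$$
By (4.1), it remains to bound $|\alpha!/i!|$. The integer $\lfloor i/p^e\rfloor-\sum_a\lfloor\alpha_a/p^e\rfloor$ is at most $n-1$, and it vanishes when $p^e>i$. Legendre's formula gives $|\alpha!/i!|\le(i+1)^{n-1}$. ∎

Corollary 4.2 will give (A2). The following observation will give (A1).

**Lemma 4.3.** *Let $U$ be a connected smooth affine $F^\circ$-scheme with étale coordinates $u$, and let $e\in U(F^\circ)$. Suppose that $A$ acts on $\mathcal O(U)\otimes F$, with $H_\nu$ acting as a differential operator of order $\le d_\nu$. Suppose that the symbols of the $H_\nu$ at $e$ have integral coefficients and algebraically independent reductions. Then the operator norm satisfies (A1).*

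*Proof.* The operator norm of $\sum c_\beta\partial_u^\beta/\beta!$ is $\max|c_\beta|_G$. Indeed, the $\partial_u^\beta/\beta!$ preserve $\mathcal O(U)$, and $c_\beta(e')$ is the value at $e'\in U(F^\circ)$ of the operator applied to $(u-u(e'))^\beta$.

If $P$ has weight $\le k$, its symbol of order $k$ at $e$ has Gauss norm $|P^{[k]}|_G$, by the independence assumption. The coefficients of this symbol are the $c_\beta(e)/\beta!$ with $|\beta|=k$, and $|\beta!|\ge\omega^k$. ∎

### 4.2. The spectrum and the radii, the case of the projective line

*Proof of Theorem 1.1.* The substitution $t\mapsto\theta-T$ transforms $\tau$ into $\partial$, and $\mathbf L$ into (1.2). Moreover,
$$(\theta-T)^{-1}=-\frac1{Q(T)}\cdot\frac{Q(T)-Q(\theta)}{T-\theta}.$$
The last fraction is a polynomial of degree $m-1$ in $T$, whose coefficients form a basis of $\Lambda$. It follows that (1.2) has the form (1.1), and that $H_{d,i}$ acts with order $\le d$. By Theorem 3.2, it suffices to show that the operator norm is admissible.

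For $x\in Y(F^\circ)$, the element $\theta-x$ is a unit of $\Lambda$. Right multiplication, through $t\mapsto\theta-x$, makes the polynomials over $F^\circ$ on $\mathrm{Mat}_n(\Lambda)$ into a $\Gamma$-module. On it, $\mathbf G_i$ acts as $G_{i,n-1}(x)$. Corollary 4.2 gives (A2).

For (A1) we apply Lemma 4.3 at the identity matrix. The formula above identifies the cotangent space, over $F^\circ$, with the space of matrices $\Phi(T)$ of polynomials of degree $\le m-1$. The symbols of the $H_{d,i}$ are the coefficients of $\det(\xi+\Phi(T))$. It is enough to prove that every
$$f=\xi^n+\sum f_d(T)\xi^{n-d}\in\widetilde F[T,\xi],\qquad\deg f_d\le d(m-1),$$
is such a determinant. We use the classical spectral curve argument.

The monic factors of $f$ satisfy the same degree conditions, so we may assume that $f$ is irreducible. Let $\varpi:C\to\mathbb P^1$ be the smooth projective curve with function field $\widetilde F(T)[\xi]/(f)$. By integrality, $\xi$ is a section of $\varpi^*\mathcal O(m-1)$. Choose a line bundle $\mathcal M$ on $C$ without cohomology. Then $\varpi_*\mathcal M\simeq\mathcal O(-1)^n$, and multiplication by $-\xi$ is the required matrix $\Phi$. ∎

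### 4.3. The spectrum and the radii, the case of a curve of higher genus

**Convention 4.4.** Here $X$ has genus $g\ge2$, the integer $n\ge2$ is prime to $p$, and $Y\subset X$ is an affine open subset as in Convention 2.1.

Opers form an affine space under the space of operators of order $\le n-2$. The order filtration of that space has graded pieces $H^0(X_F,\Omega^d)$, for $2\le d\le n$. Choose an oper $L_0$, and lifts $D_\nu$ of $F^\circ$-bases of the modules $H^0(X,\Omega^d)$. This gives a linear family with $N=(n^2-1)(g-1)=\dim\mathrm{Bun}$.

Half-densities on $\mathrm{Bun}$ are the sections of $\mathcal L=\det R\Gamma(X,-)^{\otimes n}$. Let $x\in Y(F^\circ)$ and $t=T-T(x)$. Let $\mathrm{Bun}^x\to\mathrm{Bun}$ be the torsor of trivializations on the formal disk at $x$. The loop group acts on $\mathrm{Bun}^x$ by regluing, and its determinant central extension acts on $\mathcal L$, at the critical level [BL94]. We map $\mathfrak{gl}_n$ onto $\mathfrak{sl}_n$ by removing the trace. Then elements of $\mathfrak z$ preserve the local sections of $\mathcal L$ that come from $\mathrm{Bun}_F$.

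**Theorem 4.5** ([BD, §§3.2–3.3], [Fre07], [CM09]). *The algebra $A$ acts on $\mathcal L$ over $\mathrm{Bun}_F$ by differential operators. For every $x$, the element $\tau^r(S_d)$ acts as $(\partial^ra_d)(x)\in A$. The element $H_\nu$ has order $d_\nu$, and its symbol is, up to sign, the corresponding coordinate of the Hitchin map.*

The formula for $\tau^r(S_d)$ expresses that $\mathbf L$ is the universal oper under the Feigin–Frenkel isomorphism; both are described by the Miura transformation. The other usual convention replaces each oper by its adjoint, which has the same radii.

**Remark 4.6.** Very stable bundles are stable, and they exist in every characteristic. We recall the dimension count [Lau88, CL16]. For a nilpotent Higgs field $\phi$ on a bundle $E$, let $\mathfrak p\supset\mathfrak n$ be the sheaves of endomorphisms that preserve, respectively lower, the flag $(\ker\phi^i)$. The deformations of $(E,\text{flag},\phi)$ are governed by $\operatorname{ad}\phi:\mathfrak p\to\mathfrak n\otimes\Omega$. This map is generically surjective, since the centralizer of $\phi$ has rank $\operatorname{rk}\mathfrak p-\operatorname{rk}\mathfrak n$. The strata of the nilpotent cone for $\mathrm{GL}_n$ thus have dimension $\chi(\mathfrak n\otimes\Omega)-\chi(\mathfrak p)=n^2(g-1)$, the dimension of the stack of bundles. Scaling $\phi$ shows that a general stable bundle is very stable.

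Let $\mathcal E\in\mathrm{Bun}(F^\circ)$ have very stable reduction. Since $p\nmid n$, the stable locus is a smooth Deligne–Mumford stack. Choose a connected affine étale neighborhood $U$ of $\mathcal E$, with étale coordinates $u_1,\dots,u_N$ vanishing at $\mathcal E$, and a trivialization of $\mathcal L$. We give $A$ the operator norm on $\mathcal O(U)\otimes F$.

*Proof of Theorem 1.4(1).* By very stability, the reductions of the $N$ symbols of the $H_\nu$ at $\mathcal E$ have no common zero other than $0$. They form a homogeneous system of parameters, so they are algebraically independent. Lemma 4.3 gives (A1).

For (A2), note that $\gamma\mapsto\gamma\det(\gamma)^{-1/n}$ is a homomorphism from $\Gamma$ to its subgroup $\Gamma_1$ of determinant one. It is defined over $\mathbb Z_p$ because $p\nmid n$, and its derivative removes the trace.

Elements of $\Gamma_1(S)$ preserve the complement $t^{-1}S[t^{-1}]^n$ of $S[[t]]^n$. So the determinant central extension splits canonically over $\Gamma_1$. This splitting is defined over $\mathbb Z$ and is equivariant for constant loops. The Lie algebra of $\Gamma_1$ over $F$ has no nonzero invariant character, so the derivative is the standard splitting used to define $\mathfrak z$.

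The action of $\Gamma_1$ is infinitesimal, hence it lifts to the affine scheme $U^x=U\times_{\mathrm{Bun}}\mathrm{Bun}^x$. Thus $\mathcal V=H^0(U^x,\mathcal L)$ is a $\Gamma$-module. As $U^x\to U$ is faithfully flat, $\mathcal V\cap(\mathcal O(U)\otimes F)=\mathcal O(U)$. By Theorem 4.5, $\mathbf G_i$ acts on $\mathcal O(U)\otimes F$ as $G_{i,n-1}(x)$. Corollary 4.2 gives (A2), and Theorem 3.2 applies. ∎

*Proof of Theorem 1.4(2).* Let $\psi=\sum\psi_\beta u^\beta$ be a nonzero solution.

Suppose that $\psi$ converges on the closed polydisk of radius $r<1$, with norm $|\psi|_r$. An element $P\in A(l,l)$ acts as $\sum_{|\beta|\le l}c_\beta\partial_u^\beta/\beta!$, where the Taylor coefficients of $c_\beta$ are bounded by $\|P\|$. Hence
$$|P(\sigma)|\,|\psi|_r=|P\psi|_r\le\|P\|\,r^{-l}|\psi|_r.$$
Applying this to the powers of $P$ gives $\mathcal G_1(\Sigma,\sigma)\le r^{-1}$. By part (1), $r\le R_1(\sigma)$.

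Conversely, let $\mathcal N$ be the space spanned by the functionals $\delta_\beta:f\mapsto(\partial_u^\beta f/\beta!)(\mathcal E)$. The $\delta_\beta$ are orthonormal for the dual norm. The algebra $A$ acts on $\mathcal N$ on the right, and $\|vP\|\le\|v\|\|P\|$. The graded module of the order filtration is the ring $F[\eta_1,\dots,\eta_N]$ of symbols at $\mathcal E$.

A polynomial ring is finite and free over a homogeneous system of parameters. Lifting a homogeneous basis from $\widetilde F$, degree by degree, shows that $F^\circ[\eta]$ is finite and free over $F^\circ[H]$. Lift this basis to elements $\mathbf e_i\in\mathcal N$, weighted by their orders. Then $\mathcal N=\bigoplus\mathbf e_iA$, and the order equals the weight. The Gauss norm of the top part of $v$ is that of its symbol, so (A1) holds for $\mathcal N$ by (2.1).

If $|\beta|=l$, then $\delta_\beta\in\mathcal N(l,l)$. Since $(\mathbf e_iP)(\psi)=P(\sigma)\,\mathbf e_i(\psi)$, Proposition 3.5 gives, for large $l$,
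$$|\psi_\beta|=|\delta_\beta(\psi)|\le e^{4\varepsilon l}R_1(\sigma)^{-l}\max_i|\mathbf e_i(\psi)|.$$
So $\psi$ converges on the open polydisk of radius $R_1(\sigma)$. ∎

## 5. Finer description of the spectrum by polynomial solutions

**Convention 5.1.** We return to (1.1), with $Q=\prod_{i=1}^m(T-t_i)$ and $|t_i-t_j|=1$ for $i\ne j$. Then $\mathrm{Mat}_n(\Lambda)=\mathrm{Mat}_n^m$. We put $\|P\|_{\mathcal P}=\sup_{\mathcal P}|P|$ and $\kappa=(m-1)n(n-1)/2$.

Points of $\mathcal P$ are solvable, so $\|\cdot\|_{\mathcal P}\le\|\cdot\|$ by Theorem 1.1. Hence (A2) and Lemma 3.3(1) hold for $\|\cdot\|_{\mathcal P}$. We shall prove (A1) by means of traces. The first lemma is known [MTV09]; here it is a consequence of (4.2).

**Lemma 5.2.** *If $f\neq0$ is a polynomial on $\mathrm{Mat}_n^m$ and $Pf=P(\sigma)f$ for all $P\in A$, then $\sigma\in\mathcal P$.*

*Proof.* In (4.2) we have $c_kf=0$ for $k>\deg f$, whatever $x$ is. So $G_{i,n-1}(\sigma)=0$ for large $i$. By (2.3), the same holds for all the $G_{i,b}(\sigma)$. ∎

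### 5.1. Traces of the Hamiltonians

Let $N^-$ and $N^+$ be the lower and upper unipotent groups. The Hamiltonians commute with left translations by $\mathrm{GL}_n^m$, and with diagonal right translations. So they act on the functions on the big cell of $\mathrm{GL}_n^m$ that are invariant under $(N^-)^m$ on the left and under $N^+$ on the right.

These are the functions on the slice formed by the points $(z_iu_i)_i$, with $z_i$ diagonal, $u_i\in N^+$ and $u_m=1$. Its coordinates are the entries $z_{ia}$ of the $z_i$, and the $\kappa$ entries $y_{iab}$ of the $u_i$, for $i<m$ and $a<b$. For $\lambda\in\mathbb Z^{nm}$, an element $P$ of weight $\le k$ acts on $z^\lambda F[y]$ by a finite sum
$$\sum_{\alpha,\beta}P_{\alpha\beta}(\lambda)\,y^\alpha\partial_y^\beta,\qquad\deg P_{\alpha\beta}\le k-|\beta|.$$

Write $\lambda_{ia}$ and $\eta_{iab}$ for the symbols of $z_{ia}\partial/\partial z_{ia}$ and $\partial/\partial y_{iab}$. The symbol of $P$ is $\widehat{P^{[k]}}$, where $f\mapsto\hat f$ is the homomorphism $F^\circ[H]\to F^\circ[\lambda,y,\eta]$, extended to $F$, that sends $\bar L$ to
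$$\det(\xi-\Phi(T)),\qquad\Phi(T)=\sum_i\frac{\Phi_i}{T-t_i}.$$
The matrices $\Phi_i$ represent a covector under the trace pairing. They are determined by three conditions:

- $\Psi_i=u_i\Phi_iu_i^{-1}$ is lower triangular, with diagonal $(\lambda_{ia})_a$;
- $\sum_i\Phi_i$ is upper triangular;
- $\eta_{iab}=(u_i^{-1}\Psi_i)_{ba}$ for $i<m$ and $a<b$.

Let $\hat f_\alpha(\lambda)$ be the coefficient of $y^\alpha\eta^\alpha$ in $\hat f$. With new variables $s_1,\dots,s_{n-1}$ and $\ell_{iab}=s_a+\dots+s_{b-1}$, put
$$J_r(f,\lambda)=\sum_{|\alpha|=r}\alpha!\,\hat f_\alpha(\lambda)\,\ell^{-\alpha}\in F(s).$$

**Lemma 5.3.** *For $P$ of weight $\le k$ and $\lambda\in(F^\circ)^{nm}$, we have $|J_r(P^{[k]},\lambda)|_G\le\omega^{r-k}\|P\|_{\mathcal P}$.*

*Proof.* Grade $F[y]$ by the diagonal torus, giving $y_{iab}$ the character $w_{iab}=v_a\cdots v_{b-1}$. The graded pieces of $z^\lambda F[y]$ are finite-dimensional and stable under $A$. The graded trace of $P$ is
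$$\Theta(\lambda)=\sum_\alpha\alpha!\,P_{\alpha\alpha}(\lambda)\frac{w^\alpha}{(1-w)^{\alpha+\mathbf 1}}\in F[[v]].$$

A fixed graded piece consists of polynomials on $\mathrm{Mat}_n^m$ once all the $\lambda_{ia}-\lambda_{i,a+1}$ and $\lambda_{in}$ are large. Indeed, the denominators of the $y_{iab}$ are products of leading principal minors. By Lemma 5.2, the corresponding coefficient of $\Theta(\lambda)$ is then bounded by $\|P\|_{\mathcal P}$. By density, this holds for all $\lambda\in\mathbb Z_p^{nm}$.

Write $\Theta=\sum_\gamma\Theta_\gamma\binom\lambda\gamma$. Taking finite differences, the coefficients of each series $\Theta_\gamma$ are bounded by $\|P\|_{\mathcal P}$. Clearing denominators, the rational function $\Theta_\gamma$ has Gauss norm at most $\|P\|_{\mathcal P}$.

Substitute $v=1-s$. The lowest homogeneous part of $1-w_{iab}$ is $\ell_{iab}$, which has Gauss norm $1$. So the lowest homogeneous part of $\Theta_\gamma$ also has Gauss norm at most $\|P\|_{\mathcal P}$.

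Let $|\gamma|=k-r$. Only the $\alpha$ with $|\alpha|\le r$ contribute to $\Theta_\gamma$. Its part of lowest possible degree is $\gamma!\,\ell^{-\mathbf 1}$ times the coefficient of $\lambda^\gamma$ in $J_r(P^{[k]},\lambda)$. Finally, $J_r(P^{[k]},\lambda)$ is homogeneous of degree $k-r$ in $\lambda$, and $|\gamma!|\ge\omega^{k-r}$. ∎

### 5.2. A computation modulo $p$

The next argument is modelled on Fedder's criterion for Frobenius splitting [Fed83].

**Lemma 5.4.** *Let $f\in\widetilde F[H]$ be nonzero, and let $q>\deg f$ be a power of $p$. There exist $\lambda\in\widetilde F^{nm}$ and $f'\in\widetilde F[H]$, of degree $\le\kappa(q-1)$, such that $(\widehat{ff'})_{(q-1,\dots,q-1)}(\lambda)\ne0$.*

*Proof.* We work over $\widetilde F$. For fixed $\lambda$, the symbol map takes values in the affine subspace $\mathrm{Op}_\lambda$ defined by
$$(Q^d\bar a_d)(t_i)=(-Q'(t_i))^d\,e_d(\lambda_{i1},\dots,\lambda_{in}),$$
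where $e_d$ is the elementary symmetric polynomial. These subspaces have dimension $N-nm=\kappa$, and they cover the parameter space.

Put $\lambda_a(T)=\sum_i\lambda_{ia}/(T-t_i)$. The $Q\lambda_a$ are arbitrary polynomials of degree $\le m-1$. So a general $\lambda$ has two properties:

- $f$ does not vanish identically on $\mathrm{Op}_\lambda$;
- for $a<b$, the function $\lambda_a-\lambda_b$ has $m-1$ distinct zeros $x\in\widetilde F\setminus\{t_i\}$, and $\lambda_c(x)\ne\lambda_a(x)$ for $c\ne a,b$.

For each of the $\kappa$ triples $\iota=(a,b,x)$, let $Z_\iota$ be the value of $\bar L$ at $(T,\xi)=(x,\lambda_a(x))$. It is an affine function of $H$.

Expand in $(y,\eta)$. Up to terms of order $\ge2$, the diagonal entries of $\Phi(x)$ are the $\lambda_c(x)$, and the entries $(a,b)$ and $(b,a)$ are
$$Y_\iota=\sum_{i<m}\frac{\lambda_{ia}-\lambda_{ib}}{x-t_i}\,y_{iab},\qquad Y'_\iota=\sum_{i<m}\frac{t_i-t_m}{(x-t_i)(x-t_m)}\,\eta_{iab}.$$
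By Cauchy's determinant, the $Y_\iota$ and $Y'_\iota$ form a linear coordinate system. In $\det(\lambda_a(x)-\Phi(x))$, only the transposition $(a\,b)$ contributes in order $\le2$. Hence
$$\hat Z_\iota=c_\iota Y_\iota Y'_\iota+(\text{terms of order}\ge3),\qquad c_\iota\ne0.$$
The $Z_\iota$ therefore have a common zero on $\mathrm{Op}_\lambda$ and are linearly independent there. So they are affine coordinates on $\mathrm{Op}_\lambda$.

Let $Z^\gamma$ be a monomial of lowest degree in $f|_{\mathrm{Op}_\lambda}$, and put $f'=\prod Z_\iota^{q-1-\gamma_\iota}$. The part of $\widehat{ff'}$ of degree $2\kappa(q-1)$ is a combination of the monomials $\prod(Y_\iota Y'_\iota)^{q-1-\gamma_\iota+\gamma'_\iota}$ with $|\gamma'|=|\gamma|$.

The ideal generated by the $q$-th powers of the coordinates does not depend on the linear coordinate system. Modulo this ideal, exactly the term $\gamma'=\gamma$ survives. In degree $2\kappa(q-1)$, the quotient is spanned by $\prod(y_{iab}\eta_{iab})^{q-1}$. So this monomial has a nonzero coefficient. ∎

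*Proof of Theorem 1.3.* Let $P$ have weight $\le k$, and normalize $f=P^{[k]}$ so that $|f|_G=1$. Choose a power $q$ of $p$ with $k<q\le p(k+1)$, and put $r=\kappa(q-1)$. Apply Lemma 5.4 to the reduction of $f$, and lift $\lambda$ and $f'$ to $F^\circ$.

Among the $\alpha\in\mathbb N^\kappa$ with $|\alpha|=r$, the number $|\alpha!|$ is largest exactly at $(q-1,\dots,q-1)$. Indeed, for $p^e\le q$ we have $\sum_\iota\lfloor\alpha_\iota/p^e\rfloor\ge\kappa(q/p^e-1)$. For $p^e=q$, equality forces every $\alpha_\iota$ to be $q-1$. Therefore
$$|J_r(ff',\lambda)|_G=|(q-1)!|^\kappa\ge\omega^r.$$

On the other hand, each monomial $H^\beta$ of $f'$ has weight $k_\beta\le n\kappa q$, and $fH^\beta$ is the top part of $Pb_\beta$. By Lemmas 5.3 and 3.3(1),
$$|J_r(fH^\beta,\lambda)|_G\le\omega^{r-k-k_\beta}\|Pb_\beta\|_{\mathcal P}\le(k+2)^c\,\omega^{r-k}\|P\|_{\mathcal P}.$$
Comparing the two estimates gives $\omega^k\le(k+2)^c\|P\|_{\mathcal P}$, which is (A1).

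So $\|\cdot\|_{\mathcal P}$ is admissible. Its spectrum is the polynomially convex hull of $\mathcal P$, which has the same extremal functions as $\mathcal P$. Theorem 3.2 concludes the proof. ∎

**Remark 5.5.** Theorem 1.3 needs an assumption on $Q$. For $n=1$ and $Q=T^2$, the operator $\partial-b/T^2$ is solvable whenever $|b|\le\omega$, while the coefficient of $T^{-2}$ vanishes on $\mathcal P$.

**Remark 5.6.** By Theorem 1.3 and the Shilov idempotent theorem [Ber90, Theorem 7.4.1], every nonempty open and closed subset of $\Sigma$ meets $\mathcal P$. We do not know whether $\Sigma$ is always the topological closure of $\mathcal P$. We expect Theorem 1.4 to extend to other simple groups. The main missing ingredient is an analogue of Proposition 4.1.

## References

- [ALTZ14] A. Alexandrov, S. Leurent, Z. Tsuboi, A. Zabrodin, *The master T-operator for the Gaudin model and the KP hierarchy*, arXiv:1306.1111.
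- [AY26] T. Abe, H. Yu, *A Lefschetz fixed-point formula for moduli of isocrystals*, arXiv:2612.37293.
- [Azz23] T. A. Azzouz, *Spectrum of p-adic linear differential equations II: Variation of the spectrum*, arXiv preprint, 2023.
- [Azz24] T. A. Azzouz, *Spectrum of p-adic linear differential equations I: The shape of the spectrum*, Selecta Math. 30 (2024).
- [Bal10] F. Baldassarri, *Continuity of the radius of convergence of differential equations on p-adic analytic curves*, Invent. Math. 182 (2010).
- [BD] A. Beilinson, V. Drinfeld, *Quantization of Hitchin's integrable system and Hecke eigensheaves*, manuscript.
- [BE21] S. Boucksom, D. Eriksson, *Spaces of norms, determinant of cohomology and Fekete points in non-Archimedean geometry*, Adv. Math. 378 (2021).
- [Ber90] V. Berkovich, *Spectral theory and analytic geometry over non-Archimedean fields*, AMS, 1990.
- [Beu02] F. Beukers, *On Dwork's accessory parameter problem*, Math. Z. 241 (2002).
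- [BL94] A. Beauville, Y. Laszlo, *Conformal blocks and generalized theta functions*, Comm. Math. Phys. 164 (1994).
- [Bou07] I. Bouw, *The accessory parameter problem in positive characteristic*, arXiv:0705.0458.
- [BT16] R. Bezrukavnikov, R. Travkin, *Quantization of Hitchin integrable system via positive characteristic*, arXiv:1603.01327.
- [CL16] P.-H. Chaudouard, G. Laumon, *Un théorème du support pour la fibration de Hitchin*, arXiv:1407.3562.
- [CM09] A. Chervov, A. Molev, *On higher order Sugawara operators*, Int. Math. Res. Not. (2009), arXiv:0808.1947.
- [DR80] B. Dwork, P. Robba, *Effective p-adic bounds for solutions of homogeneous linear differential equations*, Trans. AMS 259 (1980).
- [Dwo81] B. Dwork, *Arithmetic theory of differential equations*, Symposia Math. 24 (1981).
- [Dwo90] B. Dwork, *Differential operators with nilpotent p-curvature*, Amer. J. Math. 112 (1990).
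- [EFK23] P. Etingof, E. Frenkel, D. Kazhdan, *Hecke operators and analytic Langlands correspondence for curves over local fields*, Duke Math. J. 172 (2023).
- [Fed83] R. Fedder, *F-purity and rational singularity*, Trans. AMS 278 (1983).
- [Fre07] E. Frenkel, *Langlands correspondence for loop groups*, Cambridge Univ. Press, 2007.
- [GLZ06] S. Garoufalidis, T. Lê, D. Zeilberger, *The quantum MacMahon Master Theorem*, Proc. Natl. Acad. Sci. USA 103 (2006).
- [KMT24] S. Karp, E. Mukhin, V. Tarasov, *Positivity and universal Plücker coordinates for spaces of quasi-exponentials*, arXiv:2405.20229.
- [Lau88] G. Laumon, *Un analogue global du cône nilpotent*, Duke Math. J. 57 (1988).
- [MR14] A. Molev, E. Ragoucy, *The MacMahon Master Theorem for right quantum superalgebras and higher Sugawara operators for $\widehat{\mathfrak{gl}}_{m|n}$*, Mosc. Math. J. 14 (2014), arXiv:0911.3447.
- [MTV09] E. Mukhin, V. Tarasov, A. Varchenko, *Schubert calculus and representations of the general linear group*, J. Amer. Math. Soc. 22 (2009).
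- [PP13] J. Poineau, A. Pulita, *The convergence Newton polygon of a p-adic differential equation III*, arXiv:1308.0859.
- [PP15] J. Poineau, A. Pulita, *The convergence Newton polygon of a p-adic differential equation II*, Acta Math. 214 (2015).
- [Rob75] P. Robba, *On the index of p-adic differential operators I*, Ann. of Math. 101 (1975).
- [Sic62] J. Siciak, *On some extremal functions and their applications in the theory of analytic functions of several complex variables*, Trans. AMS 105 (1962).
- [Tal06] D. Talalaev, *The quantum Gaudin system*, Funct. Anal. Appl. 40 (2006).
- [Zah75] V. Zaharjuta, *Transfinite diameter, Čebyšev constants, and capacity for compacta in $\mathbb C^n$*, Math. USSR Sb. 25 (1975).
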